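\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}

\title[On the mean-field bound for upper tails]{On the mean-field bound for upper tails \\ in sparse random graphs and product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
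When is the upper tail of a polynomial in independent random variables explained by changing the law of each variable separately? The least relative entropy $\Phi(t)$ of a product measure under which the mean is at least $t$ is known to give the tail exponent for many subgraph counts in $\cG_{n,p}$. However, the general theorems of this kind fail well before the expected range of $p$, and the sharp results rest on combinatorial arguments tailored to each problem.

We prove an inequality that holds on every product space and involves neither the number of variables nor their distributions. Consider a sum of nonnegative terms, each depending on at most $d$ variables. The probability that some subfamily of the terms has total at least $t$, while any two variables occur together in terms of total at most $b$, is at most
$\exp[-\min\{\Phi((1-\e)t),\,c(d,\e)\,t/b\}]$.

It follows, under mild conditions, that the upper tail exponent for the number of triangles in an arbitrary random graph with independent edges has the order of the minimum of $\Phi$ and the mean, and is given asymptotically by $\Phi$ when $\Phi$ is much smaller than the mean. We also find the asymptotic upper tail rate for cliques in sparse random hypergraphs down to the density at which this rate is comparable to the mean. Finally, the upper tail of every Boolean polynomial with nonnegative coefficients is explained by logarithmically many rounds of product measures.
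\end{abstract}

\maketitle

\section{Introduction}

Chernoff's bound says that a sum of independent variables exceeds $t$ with probability at most $e^{-\Phi(t)}$, where $\Phi(t)$ is the least entropy needed to move its mean to $t$ while keeping the variables independent. Much of the work on upper tails in random graphs (see \cite{JR02,JOR,CV,CD,HMS} and their references) concerns the nonlinear version of this statement.

\begin{question*}
For which polynomials of independent random variables, such as the number of triangles in a sparse random graph, is the upper tail governed by the cheapest product measure that raises the mean?
\end{question*}

For subgraph counts in $\cG_{n,p}$ with $p$ fixed, this \emph{mean-field} prediction was confirmed by Chatterjee and Varadhan \cite{CV}. Chatterjee and Dembo \cite{CD} proved it for functions whose gradient has low complexity, which covers triangles for $p\ge n^{-1/42}\log n$. Lubetzky and Zhao \cite{LZ} solved the resulting variational problem for triangles and cliques, and general graphs were treated in \cite{BGLZ}. They also suggested that for triangles the prediction remains valid whenever $\frac{\log n}{n}\ll p\ll1$, a range in which the order of the exponent was known from \cite{Cha,DK}.

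The general theory was then improved in \cite{Eld,Aus,CoD,Aug,CDP}, reaching about $p=n^{-1/2}$ for triangles. The full range was obtained by Harel, Mousset and Samotij \cite{HMS} by a different method, later extended to all regular graphs \cite{BB} and to irregular graphs \cite{BK,CHMS}. That method reduces the problem to enumerating certain extremal configurations, which has to be done anew in each model. It is designed for situations in which planting a configuration is the best strategy. For \emph{lower} tails, in contrast, Kozma and Samotij \cite{KS} proved a general theorem that gives the optimal range for all subgraph counts (see \cite{JPPS,KP} for the critical window).

Our aim is a general theorem for upper tails. Let $\mu=\mu_1\otimes\dots\otimes\mu_N$ be a product of arbitrary probability measures, and let $d\ge2$. A \emph{nonnegative polynomial of degree $d$} is a sum
\[
f(x)=\sum_{S\subseteq[N],\ |S|\le d} f_S(x),
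\]
where each $f_S$ is measurable, takes values in $[0,\infty)$, and depends only on $x_S=(x_i)_{i\in S}$.

\begin{definition*}[Mean-field problem and light part]
For $t>0$ let
\begin{equation}\label{eq:Phi}
\Phi(t):=\inf\big\{\KL{\pi}{\mu}\;:\;\pi\text{ is a product measure with }\E_\pi f\ge t\big\},
\end{equation}
where $\mathrm{KL}$ denotes relative entropy. For $b>0$, the \emph{$b$-light part} of $f$ is
\[
f^{[b]}(x):=\max\Big\{\sum_S g_S\;:\;0\le g_S\le f_S(x)\text{ for all }S,\quad \sum_{S\ni i,j}g_S\le b\text{ for all }i\ne j\Big\}.
\]
\end{definition*}

The weights $g_S$ are chosen after seeing $x$, and nothing limits the weight carried by a single coordinate. The following is our main result.

\begin{theorem}\label{thm:main}
For every nonnegative polynomial $f$ of degree $d$ on any product space, all $t,b>0$ and all $0<\e<1$,
\begin{equation}\label{eq:main}
\mu\big(f^{[b]}\ge t\big)\le\exp\Big[-\min\Big\{\Phi\big((1-\e)t\big),\ c\,\frac tb\Big\}\Big],
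\qquad\text{where } c=\Big(\frac{\e^2}{16d^3}\Big)^{d+2}.
\end{equation}
\end{theorem}

The term $\Phi$ appears with constant $1$, and there is no hypothesis on the gradient of $f$, on $N$, or on the measures $\mu_i$. When every two coordinates occur together in boundedly many bounded terms, $f$ is its own light part, and we get a two-sided estimate.

\begin{corollary}\label{cor:linear}
Let $0<\e<\delta$, and let $\cH$ be a $d$-uniform hypergraph in which any two vertices lie in at most $b$ edges. Keep each vertex $i$ independently with probability $p_i$, where $0<p\le p_i\le \frac1{24(1+\delta)}$, and let $X$ be the number of edges all of whose vertices are kept. With $t_\pm=(1+\delta\pm\e)\E X$,
\[
\min\Big\{\Phi(t_-),\,\frac cb\,\E X\Big\}\le-\log\P\big(X\ge(1+\delta)\E X\big)\le\min\big\{(1+\e)\Phi(t_+),\,C\,\E X\big\}+C\log^2(e/p),
\]
where $c,C>0$ depend only on $d,\delta,\e$.
\end{corollary}

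Two edges of a graph lie in at most one triangle. Hence the corollary applies, with $b=1$, to triangles in a random subgraph of \emph{any} graph, with edge probabilities that may vary from edge to edge. It applies in the same way to arithmetic progressions and Schur triples in a random subset of any finite set of integers.

For $\cG_{n,p}$ one has $\Phi\asymp n^2p^2\log(1/p)$ and $\E X\asymp n^3p^3$. Together with \cite{LZ}, the corollary therefore recovers the triangle theorem of \cite{HMS} in its whole range $\frac{\log n}{n}\ll p\ll1$. For inhomogeneous graphs, the sharp results we know of are confined to much denser models (see \cite{BD,CDP}). For hypergraphs with bounded codegrees, Warnke \cite{War} found the order of the exponent when sufficiently dense clusters exist.

\begin{remark}
The second term in \eqref{eq:main} cannot be dropped: for triangles with $1\ll np\ll\log n$ the exponent has order $\E X\ll\Phi$ (see \cite{DK,HMS}). Also, the coordinates need not be Boolean. For instance, Theorem~\ref{thm:main} applies with $f^{[1]}=f$ to the number of edges in a random geometric graph on independent points of an arbitrary space.
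\end{remark}

When codegrees are unbounded, one has to check that little of $f$ is lost in passing to $f^{[b]}$. We reduce this to a deterministic estimate. A \emph{Boolean polynomial} is $f=\sum_{|S|\le d}a_S\prod_{i\in S}x_i$, where $a_S\ge0$ and the $x_i$ are independent Bernoulli variables with means $p_i\ge p>0$. For an integer $q$, define
\[
\psi(q):=\max_{S_1,\dots,S_q}\ \sum_{S\,:\ |S\cap S_j|\ge2\text{ for some }j}\ a_S\prod_{i\in S\setminus(S_1\cup\dots\cup S_q)}p_i ,
\]
where the maximum is over sets with $a_{S_j}>0$, repetitions allowed. In words, we plant $q$ monomials and take the expected weight of the monomials that share two variables with one of them.

\begin{theorem}\label{thm:boolean}
Let $f$ be a Boolean polynomial of degree $d$, let $t\ge\E f>0$ and let $0<\e<1$. If $\psi(q)\le\e t/16$, then
\[
\min\Big\{\Phi\big((1-\e)t\big),\,\frac{cq}{\log(e/p)}\Big\}-\log2\le-\log\P(f\ge t)\le(1+\e)\,\Phi\big((1+\e)t\big)+C\log^2(e/p),
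\]
where $c,C>0$ depend only on $d$ and $\e$.
\end{theorem}

For subgraph counts, $\psi$ is bounded by one application of H\"older's inequality. In this way we determine the upper tail of the number of $k$-cliques in the random $r$-uniform hypergraph for $p$ down to a polylogarithmic factor above $n^{-r/\Delta}$, where $\Delta=\binom{k-1}{r-1}$; see Theorem~\ref{thm:cliques}. Liu and Zhao \cite{LiZ} found this rate for $p$ above a small negative power of $n$, and Cook, Dembo and Pham \cite{CDP} extended the range to about $n^{-1/(\Delta+1)}$.

Corollary~\ref{cor:general} confirms the mean-field prediction for every fixed hypergraph of maximum degree $\Delta\ge2$, in any host containing a positive density of its copies, when $np^\Delta$ exceeds a power of $\log n$. For graphs in $\cG_{n,p}$ itself this does not improve on \cite{HMS,BB,BK,CHMS}.

Lastly, the mean-field prediction can be wrong, as it is in the Poisson regime above. In \S\ref{sec:adaptive} we show that for every Boolean polynomial it becomes correct once the product measure may be updated $O(\log N)$ times.

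The proof of Theorem~\ref{thm:main} conditions on a small random set of coordinates in order to reduce correlations. This idea goes back to Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}. It was applied to mean-field free energies by Jain, Koehler and Risteski \cite{JKR}, and to lower tails in \cite{KS}, which is the work closest to ours. Passing to a subfamily with bounded degrees is familiar from \cite{JR02,War}. What we add is to count the pairs of coordinates that are correlated \emph{at the observed configuration}. After conditioning on an event of probability $e^{-D}$, and then on the random set of coordinates, there are only $O(D)$ such pairs on average. They can therefore affect only $O(bD)$ of the weight of any light subfamily.

\subsection*{Notation and organization}
We write $A\lesssim B$ for $A=O(B)$ and $A\ll B$ for $A=o(B)$; the symbols $\asymp$ and $\sim$ have their usual meaning. In the Boolean setting $\ell:=\log(e/p)$, and $I_p(u)=u\log\frac up+(1-u)\log\frac{1-u}{1-p}$ is the relative entropy between Bernoulli laws.

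Section~\ref{sec:lower} gives the constructions that bound the tail probability from below. Theorems~\ref{thm:main} and~\ref{thm:boolean} are proved in \S\ref{sec:upper}. Hypergraph cliques and general subgraph counts are treated in \S\ref{sec:cliques}, and adaptive tilting in \S\ref{sec:adaptive}.

\section{Lower bounds by tilting}\label{sec:lower}

There are two constructions, one for each term of the minimum in Corollary~\ref{cor:linear}. The first is a standard change of measure.

\begin{lemma}\label{lem:tilt}
Let $f$ be a Boolean polynomial of degree at most $d$, let $t\ge\E f>0$ and let $0<\e\le1$. Then
\[
-\log\P(f\ge t)\le(1+\e)\,\Phi\big((1+\e)t\big)+C(d,\e)\,\ell^2 .
\]
\end{lemma}

\begin{proof}
Let $\pi$ be a product of Bernoulli laws with means $u_i$, such that $\E_\pi f\ge(1+\e)t$ and $\KL\pi\mu<\infty$. We may assume $u_i\ge p_i$, since raising $u_i$ to $p_i$ lowers the entropy and raises the mean. Thus $z_i:=d\pi_i/d\mu_i\le1/p$. As $\max f\le p^{-d}\E f\le p^{-d}t$, the event $A=\{f\ge t\}$ has $\pi(A)\ge\e p^d$.

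Put $s=\e/(2\ell)$, so that $(1+s)p^{-s}\le e^{\e/2}\le1+\e$. For $0\le z\le1/p$,
\[
z^{1+s}-1-(1+s)(z-1)\le s(1+\e)\,(z\log z-z+1).
\]
Indeed, both sides vanish at $z=1$ along with their first derivatives, and the second derivatives satisfy the same inequality. Hence $\E_\mu z_i^{1+s}\le\exp[s(1+\e)\KL{\pi_i}{\mu_i}]$. By H\"older's inequality,
\[
\pi(A)^{1+s}\le\mu(A)^s\prod_i\E_\mu z_i^{1+s}\le\mu(A)^s\exp\big[s(1+\e)\KL\pi\mu\big].
\]
Taking logarithms and dividing by $s$ proves the lemma.
\end{proof}

The second construction reveals part of the configuration before choosing the tilt.

\begin{lemma}\label{lem:poisson}
In the setting of Corollary~\ref{cor:linear}, $-\log\P(X\ge(1+\delta)\E X)\le C(d,\delta)(\E X+\ell^2)$.
\end{lemma}

\begin{proof}
Write $t=(1+\delta)\E X$. A random vertex set of density $1/d$ meets a given edge exactly once with probability $(1-1/d)^{d-1}\ge1/3$. So there is a set $V$ such that the edges meeting it exactly once contribute at least $\E X/3$ to the mean. Their contribution to $X$ is $X'=\sum_{i\in V}w_ix_i$, where the $w_i$ are nonnegative integers determined by the coordinates outside $V$.

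The variable $Y=\sum_{i\in V}p_iw_i$ has mean at least $\E X/3$ and is at most $p^{-d}\E X$. Hence $Y\ge\E X/6$ with probability at least $p^d/6$. Fix values of the coordinates outside $V$ for which this holds.

If $Y\ge2t$, then $X'\ge t$ with probability at least $p/2$, because $X'\le Y/p$. Otherwise, multiply $p_i$ by $K=4t/Y\le24(1+\delta)$ for every $i\in V$ with $w_i\ge1$. This raises the mean of $X'$ to $4t$, at an entropy cost of at most
\[
\sum_{i\,:\,w_i\ge1}Kp_i\log K\le KY\log K=4t\log K .
\]
Lemma~\ref{lem:tilt}, applied to $X'$ with threshold $2t$ and $\e=1$, completes the proof.
\end{proof}

These two lemmas give the right-hand inequalities in Corollary~\ref{cor:linear} and Theorem~\ref{thm:boolean}. The left-hand inequality in Corollary~\ref{cor:linear} is Theorem~\ref{thm:main} with $\e/(1+\delta)$ in place of $\e$, since there $X^{[b]}=X$.

\section{Proving the mean-field bound}\label{sec:upper}

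\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

Let $A$ be an event with $\mu(A)=e^{-D}>0$, and let $\nu=\mu(\,\cdot\mid A)$. Then $\nu$ has density $\rho=e^D\one_A$, and $\KL\nu\mu=D$.

For $W\subseteq[N]$, let $\rho_W$ be the function obtained from $\rho$ by integrating out the coordinates outside $W$. It is the density of the law of $x_W$ under $\nu$, and it is positive $\nu$-almost surely. We abbreviate $W\cup\{i\}$ to $W+i$.

Given $W$ and $x_W$, define a product measure $\pi^{W,x}$ as follows. For $i\notin W$, its $i$th factor is the conditional law of $x_i$ given $x_W$ under $\nu$, which has density $\rho_{W+i}/\rho_W$. For $i\in W$, its $i$th factor is $\mu_i$. For a set $S$ disjoint from $W$, the ratio
\[
R_S^W(x):=\frac{\rho_{W\cup S}(x)}{\rho_W(x)}\Big/\prod_{i\in S}\frac{\rho_{W+i}(x)}{\rho_W(x)}
\]
compares the conditional law of $x_S$ with its law under $\pi^{W,x}$. For any $F\ge0$ depending only on $x_S$,
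\begin{equation}\label{eq:change}
\E_\nu\big[F/R_S^W\mid x_W\big]\le\E_{\pi^{W,x}}F,
\end{equation}
since the left side is the integral of $F$ against $\pi^{W,x}$ over the set where $\rho_{W\cup S}>0$.

For a parameter $0<\alpha\le\frac12$, the set of \emph{correlated pairs} is
\[
\cB(W,x):=\big\{\{i,j\}\subseteq[N]\setminus W\;:\;i\ne j,\ R^W_{\{i,j\}}(x)>e^\alpha\big\}.
\]
Let $W_s$ denote the random set that contains each coordinate independently with probability $s$. The theorem rests on the following lemma.

\begin{lemma}\label{lem:key}
There is $s\in[\alpha/2,\alpha]$ such that, if $W=W_s$ and $x\sim\nu$ are independent, then
\[
\E\,\KL{\pi^{W,x}}{\mu}\le D\qquad\text{and}\qquad\E|\cB(W,x)|\le 6D/\alpha^3 .
\]
\end{lemma}

We first deduce the theorem from it. Take $A=\{f^{[b]}\ge t\}$, which we may assume has positive probability, and set
\[
\beta=\frac{\e}{2d},\qquad \alpha=\frac{\beta^2}{2d}.
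\]
The constant in \eqref{eq:main} is $c=(\alpha/2)^{d+2}$. We suppose that $D\le ct/b$ and show that $\Phi((1-\e)t)\le D$.

For each $x\in A$ fix weights $g_S=g_S(x)$ with
\[
0\le g_S\le f_S(x),\qquad\sum_Sg_S=t,\qquad\sum_{S\ni i,j}g_S\le b\quad(i\ne j).
\]
They can be chosen measurably, for example by rescaling the lexicographically first maximizer in the definition of $f^{[b]}$. Let $s$, $W$ and $x$ be as in Lemma~\ref{lem:key}.

For $i\in S$ write $S_{<i}=\{a\in S:a<i\}$. If $S\cap W=\emptyset$, then
\begin{equation}\label{eq:telescope}
R_S^W=\prod_{i,j\in S,\ i<j}R_{\{i,j\}}^{W\cup S_{<i}} .
\end{equation}
To see this, note that $R^U_{\{i,j\}}=\frac{\rho_{U+i+j}}{\rho_{U+i}}\big/\frac{\rho_{U+j}}{\rho_U}$. For fixed $j$, the product over $i$ thus telescopes to $\frac{\rho_{(W\cup S_{<j})+j}}{\rho_{W\cup S_{<j}}}\big/\frac{\rho_{W+j}}{\rho_W}$, and the product over $j$ telescopes again.

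Call $S$ \emph{good} if $S\cap W=\emptyset$ and every factor in \eqref{eq:telescope} is at most $e^\alpha$, and \emph{bad} otherwise. A good set satisfies
\begin{equation}\label{eq:good}
1/R_S^W\ge e^{-\alpha d^2/2}\ge1-\beta .
\end{equation}

We now bound the expected weight of the bad sets. Those meeting $W$ have expected weight at most $d\alpha t$. For the others, fix $x$, $S$ and $i<j$ in $S$. For every set $U$ disjoint from $S$,
\[
\P(W=U)=\Big(\frac{1-s}{s}\Big)^{|S_{<i}|}\,\P(W=U\cup S_{<i}),
\]
and $|S_{<i}|\le d-2$. Summing over $U$ gives
\[
\P_W\Big(S\cap W=\emptyset\ \text{ and }\ R^{W\cup S_{<i}}_{\{i,j\}}(x)>e^\alpha\Big)\le s^{2-d}\,\P_W\big(\{i,j\}\in\cB(W,x)\big).
\]
The right side depends on $S$ only through the pair $\{i,j\}$. Multiply by $g_S(x)$, sum over $S$ and over $i<j$ in $S$, and use $\sum_{S\ni i,j}g_S\le b$. Averaging over $x$, we obtain
\begin{equation}\label{eq:bad}
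\E\sum_{S\text{ bad}}g_S\le d\alpha t+\Big(\frac2\alpha\Big)^{d-2}b\,\E|\cB(W,x)|
\le d\alpha t+\Big(\frac2\alpha\Big)^{d-2}\frac{6ct}{\alpha^3}\le2d\alpha t=\beta^2t .
\end{equation}

By Markov's inequality, with probability at least $1-\beta$ the pair $(W,x_W)$ satisfies
\begin{equation}\label{eq:cond}
\E\Big[\sum_{S\text{ good}}g_S\ \Big|\ W,x_W\Big]\ge(1-\beta)t .
\end{equation}
Since $\E\,\KL{\pi^{W,x}}\mu\le D$, one such pair also has $\KL{\pi^{W,x}}\mu\le D/(1-\beta)$. Fix it and write $\pi=\pi^{W,x}$. By \eqref{eq:change}, \eqref{eq:good} and \eqref{eq:cond},
\[
\E_\pi f\ge\sum_{S\cap W=\emptyset}\E_\nu\big[f_S/R^W_S\mid x_W\big]\ge(1-\beta)\,\E_\nu\Big[\sum_{S\text{ good}}g_S\ \Big|\ x_W\Big]\ge(1-\beta)^2t .
\]

Finally, let $\pi'$ be the product of the measures $(1-\beta)\pi_i+\beta\mu_i$. By convexity, $\KL{\pi'}\mu\le(1-\beta)\KL\pi\mu\le D$. Since each $f_S$ is nonnegative and depends on at most $d$ coordinates,
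\[
\E_{\pi'}f\ge(1-\beta)^d\,\E_\pi f\ge(1-\beta)^{d+2}t\ge(1-\e)t .
\]
Thus $\Phi((1-\e)t)\le D$. It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $D(W)=\E_\nu\log\rho_W\in[0,D]$ be the relative entropy of the law of $x_W$. For distinct $i,j\notin W$, write $R=R^W_{\{i,j\}}$ and
\[
I_{ij}^W:=\E_\nu\log R=D(W+i+j)-D(W+i)-D(W+j)+D(W).
\]
By \eqref{eq:change}, $\E_\nu[1/R]\le1$. The function $\log z+1/z-1$ is nonnegative, and it increases for $z\ge1$. Therefore
\begin{equation}\label{eq:pointwise}
I_{ij}^W\ge\E_\nu\big[\log R+1/R-1\big]\ge(\alpha+e^{-\alpha}-1)\,\nu(R>e^\alpha)\ge\frac{\alpha^2}3\,\nu(R>e^\alpha).
\end{equation}

Consider the polynomial $\varphi(s)=\E D(W_s)$. It is nonnegative on $[0,1]$, with $\varphi(0)=0$ and $\varphi(1)=D$. Differentiating in the inclusion probability of each coordinate gives
\begin{align}
(1-s)\varphi'(s)&=\E\sum_{i\notin W_s}\big[D(W_s+i)-D(W_s)\big]=\E\,\KL{\pi^{W_s,x}}\mu,\label{eq:first}\\
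(1-s)^2\varphi''(s)&=2\,\E\sum_{i<j,\ i,j\notin W_s}I_{ij}^{W_s}.\label{eq:second}
\end{align}
By \eqref{eq:pointwise} and \eqref{eq:second}, $\varphi$ is convex. Hence $(1-s)\varphi'(s)\le\varphi(1)-\varphi(s)\le D$, which by \eqref{eq:first} is the first assertion, for every $s$.

Next, since $\varphi'\ge0$,
\[
\int_{\alpha/2}^{\alpha}\varphi''(s)\,ds\le\varphi'(\alpha)\le2D .
\]
So some $s\in[\alpha/2,\alpha]$ has $\varphi''(s)\le4D/\alpha$. For this $s$, \eqref{eq:pointwise} and \eqref{eq:second} give $\E|\cB(W_s,x)|\le(3/\alpha^2)(2D/\alpha)$.
\end{proof}

\subsection{Boolean polynomials: proof of Theorem~\ref{thm:boolean}}

In view of Lemma~\ref{lem:tilt}, only the left-hand inequality remains. We use a variant of the moment method of Janson, Oleszkiewicz and Ruci\'nski \cite{JOR}. Put
\[
m=\frac{q}{\log_2\big(16/(\e p^d)\big)},\qquad b=\frac{d^2t}{m}.
\]
Suppose $f(x)\ge t$, and let $g_S=f_S(x)\,t/f(x)$, where $f_S=a_S\prod_{i\in S}x_i$. Call a pair $\{i,j\}$ \emph{heavy} if $\sum_{S\ni i,j}g_S>b$. There are at most $\binom d2t/b\le m$ heavy pairs. Discarding the sets that contain one, we see that at least one of the following holds:
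\begin{enumerate}
\item[(a)] $f^{[b]}(x)\ge(1-\e/2)t$;
\item[(b)] there are at most $m$ pairs such that the sets containing one of them satisfy $\sum f_S(x)\ge\e t/2$.
\end{enumerate}
By Theorem~\ref{thm:main} with $\e/2$, the probability of (a) is at most $\exp[-\min\{\Phi((1-\e)t),c'm\}]$ for some $c'=c'(d,\e)>0$.

To bound the probability of (b), call an index $j$ of a sequence $(S_1,\dots,S_q)$ \emph{fresh} if $|S_j\cap S_i|\le1$ for all $i<j$. Let $Z$ be the sum of $\prod_jf_{S_j}(x)$ over all sequences with at most $m$ fresh indices. If (b) holds, every sequence formed from the sets in (b) has at most $m$ fresh indices, so $Z\ge(\e t/2)^q$.

To estimate $\E Z$, fix the set of fresh indices, in at most $2^q$ ways, and sum over $S_q,S_{q-1},\dots,S_1$ in turn. Given the earlier sets, $S_j$ contributes the factor $a_{S_j}\prod p_i$, where the product runs over the elements of $S_j$ not in those sets. Summed over $S_j$, this is at most $p^{-d}\E f\le p^{-d}t$ if $j$ is fresh, and at most $\psi(q)\le\e t/16$ otherwise. Hence
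\[
\P(\text{(b) holds})\le\frac{2^q\,(p^{-d}t)^m\,(\e t/16)^{q-m}}{(\e t/2)^q}=4^{-q}\Big(\frac{16}{\e p^d}\Big)^m=2^{-q}.
\]
Since $m$ is at least a constant multiple of $q/\ell$, adding the two probabilities proves the theorem. \qed

\section{Extension to hypergraph cliques}\label{sec:cliques}

Let $\cG^{(r)}_{n,p}$ be the random $r$-uniform hypergraph ($r$-graph) on $n$ vertices with edge probability $p$. The next theorem is the analogue for $r\ge3$ of the results on cliques in \cite{LZ,HMS}.

\begin{theorem}\label{thm:cliques}
Fix $k>r\ge3$ and $\delta>0$, and let $\Delta=\binom{k-1}{r-1}$. Let $X$ be the number of complete $r$-graphs on $k$ vertices in $\cG^{(r)}_{n,p}$. If $p\ll1$ and $np^{\Delta/r}\gg(\log n)^{1/(k-r)}$, then
\[
\lim_{n\to\infty}\frac{-\log\P\big(X\ge(1+\delta)\E X\big)}{n^rp^\Delta\log(1/p)/r!}=\theta(\delta):=
\begin{cases}
\min\{\delta^{r/k},\,r\delta/k\}&\text{if }np^\Delta\to\infty,\\
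\delta^{r/k}&\text{if }np^\Delta\to0.
\end{cases}
\]
\end{theorem}

The lower bound on $p$ says exactly that the rate is $o(\E X)$. For graphs, this is known to be the boundary of the Poisson regime \cite{HMS}.

\subsection{Proof of Theorem~\ref{thm:cliques}}

Write $K$ for the clique, $h=\binom kr=k\Delta/r$ for its number of edges, $L=\log(1/p)$ and $\sigma=np^{\Delta/r}$. Then $\E X\sim\sigma^k/k!$ and $n^rp^\Delta=\sigma^r$. We identify subgraphs of $K$ with their edge sets. A \emph{star} consists of all $\Delta$ edges through one vertex.

A \emph{fractional matching} on a family of subsets of $[k]$ assigns weights $y_A\ge0$ so that $\sum_{A\ni a}y_A\le1$ for every $a$. Its total weight is denoted $|y|$. Finner's generalized H\"older inequality \cite{Fin} states that, for a uniformly random point of $[n]^k$ and functions $0\le g_A\le1$ depending only on the coordinates in $A$,
\begin{equation}\label{eq:finner}
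\E\prod_Ag_A\le\prod_{A\,:\,y_A>0}\big(\E\, g_A^{1/y_A}\big)^{y_A}.
\end{equation}
We also use the following estimate from \cite[Corollary 3.5]{LZ}: as $p\to0$,
\begin{equation}\label{eq:quad}
I_p(p+w)\ge(1-o(1))\,w^2L\qquad\text{uniformly for }0\le w\le1-p .
\end{equation}

Two lemmas are needed. The first solves the variational problem. Its proof follows \cite{LZ}, and the formula in the case $np^\Delta\to\infty$ is due to Liu and Zhao \cite{LiZ}. The second checks the hypothesis of Theorem~\ref{thm:boolean}.

\begin{lemma}\label{lem:var}
If $p\to0$, $\sigma\to\infty$, and $np^\Delta$ tends to $0$ or $\infty$, then $\Phi((1+\delta)\E X)\sim\theta(\delta)\sigma^rL/r!$. This value is attained asymptotically by planting a set of edges.
\end{lemma}

\begin{lemma}\label{lem:psi}
Let $H$ be a fixed $r$-graph, $r\ge2$, with $k$ vertices, none isolated, $h$ edges and maximum degree $\Delta\ge2$. Let $f$ count the copies of $H$ in $\cG^{(r)}_{n,p}$. Fix $M\ge1$ and let $q=\lceil M\ell^2n^rp^\Delta\rceil$. Then $\psi(q)\ll n^kp^h$ in each of the following cases:
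\begin{enumerate}
\item[(i)] $np^\Delta\ge(\log n)^{2h}$;
\item[(ii)] $H=K$, $r\ge3$ and $np^{\Delta/r}\ge(\log n)^{3k}$.
\end{enumerate}
\end{lemma}

Both use a simple fact about fractional matchings.

\begin{claim}\label{clm:matching}
Every nonempty $J\subseteq K$ other than $K$ and the stars has a fractional matching with all weights at most $1/2$ and $|y|>|J|/\Delta$.
\end{claim}

\begin{proof}
Start with weight $1/\Delta\le1/3$ on every edge, and let $B$ be the set of vertices of degree $\Delta$ in $J$. If some edge of $J$ avoids $B$, raise its weight slightly.

Otherwise $J$ consists of all edges meeting $B$, and $2\le|B|\le k-r$. For each $a\in B$ choose an edge that meets $B$ only in $a$. Multiply all weights by $1-\gamma$, and then add $\gamma$ to each chosen edge. For small $\gamma>0$ this is still a fractional matching with weights at most $1/2$. The total changes by $\gamma(|B|-|J|/\Delta)$, which is positive because some edge contains two vertices of $B$.
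\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
For the upper bound, plant a clique on $(\delta^{1/k}+o(1))\sigma$ vertices. When $np^\Delta\to\infty$, one may instead plant all edges meeting a set of $(\delta/k+o(1))np^\Delta$ vertices. Each construction adds $\delta\E X$ to the mean, and they use $(\delta^{r/k}+o(1))\sigma^r/r!$ and $(r\delta/k+o(1))\sigma^r/r!$ edges respectively.

For the lower bound, consider edge probabilities $p+w$ with $w\ge0$ under which the mean is at least $(1+\delta)\E X$. Regard $w$ as a symmetric function on $[n]^r$ that vanishes on tuples with a repeated entry, and write $\E w^2=\kappa p^\Delta$. By \eqref{eq:quad} the entropy is at least $(1-o(1))\kappa\sigma^rL/r!$. So we may assume $\kappa=O(1)$, and we must show that $\kappa\ge\theta(\delta)-o(1)$.

Let $t(J,w)$ be the average over $[n]^k$ of the product of $w$ over the edges of $J$. Expanding the mean gives
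\[
\delta-o(1)\le\sum_{\emptyset\ne J\subseteq K}p^{-|J|}\,t(J,w).
\]
By \eqref{eq:finner}, $t(J,w)\le(\E w^2)^{|y|}$ for every fractional matching $y$ of $J$ with weights at most $1/2$. By Claim~\ref{clm:matching}, only $K$ and the $k$ stars can contribute more than $o(1)$.

For $a\in[n]$, let $z(a)\le1$ be the average of $w^2$ over the tuples with first entry $a$. Let $\gamma\to0$ sufficiently slowly, put $B=\{a:z(a)>\gamma\}$, and write $\E[z\one_B]=\lambda p^\Delta$. Then $|B|/n\le\kappa p^\Delta/\gamma$. Apply \eqref{eq:finner} to a star with the image of its center fixed, using the weights $1/\binom{k-2}{r-2}\le1/2$. This gives
\[
t(\text{star},w)\le\E\, z^{(k-1)/(r-1)}\le(\lambda+o(1))p^\Delta .
\]

Let $w'$ equal $w$ on the tuples that avoid $B$, and $0$ elsewhere. The tuples with two entries in $B$ have density $O(|B|^2/n^2)=o(p^\Delta)$. Hence $\E w'^2\le(\kappa-r\lambda+o(1))p^\Delta$, and
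\[
t(K,w')\le(\kappa-r\lambda+o(1))^{k/r}p^h .
\]
Let $K^-$ be the clique on $k-1$ vertices. It has a fractional matching with weights at most $1/2$ and total $\tau$, where $\tau=(k-1)/r$ if $k\ge r+2$ and $\tau=1/2$ if $k=r+1$. In both cases $1+\tau>k/r$, so
\[
t(K,w)-t(K,w')\le k\,\frac{|B|}n\,t(K^-,w)\lesssim p^{\Delta(1+\tau)}/\gamma\ll p^h .
\]

Altogether $\delta\le(\kappa-r\lambda)_+^{k/r}+k\lambda+o(1)$, where $0\le\lambda\le\kappa/r+o(1)$. By convexity in $\lambda$, this gives $\delta\le\max\{\kappa^{k/r},k\kappa/r\}+o(1)$. If $np^\Delta\to0$, then $|B|<1$, so $\lambda=0$ and $\delta\le\kappa^{k/r}+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:psi}]
Fix copies $S_1,\dots,S_q$ of $H$, with union $F$. Consider an embedding of $H$ that maps two edges $e_1,e_2$ into the same $S_j$. Let $J\ni e_1,e_2$ be the set of edges mapped into $F$, so that the embedding has weight $p^{h-|J|}$. Choose a set $T\subseteq e_1\cup e_2$ of $r+1$ vertices.

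A uniformly random map $V(H)\to[n]$ sends a given edge into $F$ with probability $O(q/n^r)$. It sends $T$ into the vertex set of one of the $S_j$ with probability $O(q/n^{r+1})$. Put $\Lambda=M\ell^2\lesssim\log^2n$. By \eqref{eq:finner}, the embeddings with given $J,e_1,e_2$ contribute at most a constant multiple of
\begin{equation}\label{eq:psi}
n^kp^h\cdot\Lambda^{|y|}\,p^{\Delta|y|-|J|}\,n^{-y_T}
\end{equation}
to $\psi(q)$, for any fractional matching $y$ on $J\cup\{T\}$. We choose $y$ so that the factor following $n^kp^h$ tends to $0$.

In case (i), give weight $1/\Delta$ to $T$ and to each edge of $J\setminus\{e_1,e_2\}$. The factor is at most $(\Lambda^{h-1}/np^\Delta)^{1/\Delta}\to0$.

In case (ii) we may assume that (i) fails, so that $p\le n^{-1/(2\Delta)}$. There are three possibilities.
\begin{itemize}
\item If $J$ is neither $K$ nor a star, use Claim~\ref{clm:matching} with $y_T=0$. The factor is a power of $\Lambda$ times a positive power of $p$.
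\item If $J$ is a star, put $y_T=1/\Delta$ and give each edge weight $(1-1/\Delta)/\Delta$. This is a fractional matching, since the vertices other than the center have degree less than $\Delta$. The factor is $\Lambda n^{-1/\Delta}$.
\item If $J=K$, put $y_T=1/(r+1)$. The vector $\one-y_T\one_T$ has sum $k-1$ and entries at most $1\le(k-1)/r$. It is therefore a nonnegative combination of indicators of $r$-sets with total weight $(k-1)/r$, and we use these coefficients as edge weights. Then $|y|=k/r-1/(r(r+1))$, and the factor is at most $\Lambda^{k/r}\sigma^{-1/(r+1)}$. This tends to $0$ because $\sigma\ge(\log n)^{3k}$ and $r\ge3$.\qedhere
\end{itemize}
\end{proof}

We now prove the theorem. Fix a small $\e>0$, and let $F$ be the planted set from Lemma~\ref{lem:var} for $\delta+\e$. Since $X\le p^{-h}\E X$, we have $\P(X\ge(1+\delta)\E X)\ge p^{|F|}\e p^h$. This is the required lower bound on the probability.

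For the upper bound we may pass to a subsequence. If $\sigma\ge(\log n)^{3k}$, apply Theorem~\ref{thm:boolean} with $q$ from Lemma~\ref{lem:psi} and $M$ large. The minimum there is attained by $\Phi$, and Lemma~\ref{lem:var} finishes the proof as $\e\to0$.

In the remaining range $\sigma<(\log n)^{3k}$ we have $np^\Delta\to0$ and $L\asymp\log n$. Here the argument of \cite{HMS} applies directly, and we include it. Let $q=\lceil M\sigma^rL\rceil$. Call a set $F$ of at most $hq$ edges a \emph{seed} if planting it raises the mean to at least $(1+\delta-\e)\E X$.

On the event that no seed is present, $X^q$ is at most the number of sequences of $q$ present cliques none of whose initial unions is a seed. Summing over one clique at a time, the expected number of these is at most $((1+\delta-\e)\E X)^q$. So the probability that $X\ge(1+\delta)\E X$ with no seed present is at most $e^{-\e q/(1+\delta)}$, which is negligible for large $M$.

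A seed $F$ has $n^{o(1)}$ edges. A nonempty $J\subsetneq K$ spanning $v(J)$ vertices has $r|J|<\Delta v(J)$. Hence the cliques that meet $F$ in a copy of $J$ contribute
\[
n^{k-v(J)+o(1)}p^{h-|J|}=n^{r|J|/\Delta-v(J)+o(1)}=o(1)
\]
to the conditional mean. It follows that $F$ itself contains at least $(\delta-2\e)\E X$ cliques.

Repeatedly delete from $F$ any vertex that lies in fewer than $\e\E X/(rhq)$ cliques. This threshold tends to infinity by the hypothesis on $p$. What remains has at least $(\delta-3\e)\E X$ cliques and minimum degree tending to infinity. If it has $m$ edges, then it spans $o(m)$ vertices, and \eqref{eq:finner} gives
\[
m\ge m_0=\big((\delta-3\e)^{r/k}-o(1)\big)\sigma^r/r!.
\]
Since $m=n^{o(1)}$, there are at most $n^{o(m)}m^{O(m)}=p^{-o(m)}$ such $r$-graphs with $m$ edges. Thus a seed is present with probability at most $\sum_{m\ge m_0}p^{(1-o(1))m}=p^{(1-o(1))m_0}$. Letting $\e\to0$ completes the proof. \qed

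\subsection{General subgraph counts}

Setting coefficients to zero can only decrease $\psi$. Lemma~\ref{lem:psi}(i) therefore holds in any host.

\begin{corollary}\label{cor:general}
Let $H$ be as in Lemma~\ref{lem:psi}, and let $\Gamma$ be any $r$-graph on $n$ vertices with $\gtrsim n^k$ copies of $H$. Keep each edge of $\Gamma$ independently with probability $p\ll1$, where $np^\Delta\ge(\log n)^{2h}$, and let $X$ count the surviving copies. For fixed $0<\e<\delta$ and large $n$, with $t_\pm=(1+\delta\pm\e)\E X$,
\[
(1-\e)\,\Phi(t_-)\le-\log\P\big(X\ge(1+\delta)\E X\big)\le(1+\e)\,\Phi(t_+).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:boolean} and Lemma~\ref{lem:psi}(i) with $M$ large, it suffices to check that $\Phi(t_\pm)\asymp n^rp^\Delta\ell$. For the upper bound, plant all edges of $\Gamma$ that meet a random set of $\lceil(1+2\delta)np^\Delta\rceil$ vertices. Every copy of $H$ has a vertex of degree $\Delta$, so on average this multiplies the mean by at least $1+2\delta$.

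For the lower bound, argue as in \cite[\S4.2]{LZ}. By \eqref{eq:finner} with weights $1/\Delta$, raising the edge probabilities to $p+w$ adds at most a constant multiple of $n^k\sum_{j=1}^hp^{h-j}(\E w^2)^{j/\Delta}$ to the mean. So $\E w^2\gtrsim p^\Delta$ is necessary, and \eqref{eq:quad} applies.
\end{proof}

\section{Adaptive tilting}\label{sec:adaptive}

The construction in Lemma~\ref{lem:poisson} can beat every product measure because it uses two rounds. We close by showing that a few rounds always suffice, with no assumption on pairs. The result is structural; it does not by itself compute a rate.

A \emph{$Q$-round strategy} partitions the coordinates, possibly at random, into $Q$ classes and samples the classes in order. Each class is sampled from a product measure that may depend on the past, including auxiliary randomness. The \emph{cost} of the strategy is the expected sum of the relative entropies of these product measures with respect to $\mu$. Let $\Phi_{Q,\e}(t)$ be the infimum of the costs of the $Q$-round strategies that achieve $f\ge t$ with probability at least $1-\e$.

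\begin{theorem}\label{thm:adaptive}
There is an absolute constant $C$ such that for every Boolean polynomial $f$ of degree $d$ in $N$ variables, all $t>0$, $0<\e<1$ and $Q\ge Cd^3\e^{-7}\log(N+1)$,
\[
\frac{\Phi_{Q,\e}((1-\e)t)}{1+\e}\le-\log\P(f\ge t)\le\frac{\Phi_{Q,\e}(t)+\log2}{1-\e}.
\]
\end{theorem}

The proof samples random blocks of coordinates from their conditional marginals, an idea also used in parallel sampling \cite{AGR}. The errors are controlled by Marton's coupling \cite{Mar}, which we recall.

\begin{lemma}\label{lem:marton}
Let $\nu$ and $\pi$ be probability measures on a finite product space, with $\pi$ a product. There is a coupling of $x\sim\nu$ and $y\sim\pi$ such that $\E\sum_i\P(y_i\ne x_i\mid x)^2\le2\,\KL\nu\pi$.
\end{lemma}

\begin{proof}
Generate the pairs $(x_i,y_i)$ in order, using a maximal coupling of $\nu(\,\cdot\mid x_{<i})$ and $\pi_i$. Then $\P(y_i\ne x_i\mid x)=(1-1/z_i)_+$, where $z_i=\nu(x_i\mid x_{<i})/\pi_i(x_i)$. Now use $(1-1/z)_+^2\le2(\log z+1/z-1)$, the bound $\E[1/z_i]\le1$, and the chain rule.
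\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Let $D_0=-\log\P(f\ge t)$. By the chain rule and convexity, the law of the output of a strategy has relative entropy at most its cost. If the output satisfies $f\ge t$ with probability at least $1-\e$, this relative entropy is at least $(1-\e)D_0-\log2$. This proves the right-hand inequality.

For the left-hand inequality we may assume $0<D_0<\infty$. When $f(x)\ge t$, let $g_S=f_S(x)\,t/f(x)$ and $w_i(x)=\sum_{S\ni i}g_S$, so that $\sum_iw_i\le dt$. Put $m=\e D_0/\log(N+1)$. The set $\{i:w_i(x)>dt/m\}$ has at most $m$ elements, so it takes at most $(N+1)^m$ values.

Let $B$ be its most likely value, and let $\nu$ be $\mu$ conditioned on $f\ge t$ and on this set being $B$. Then $D:=\KL\nu\mu\le(1+\e)D_0$. Under $\nu$ we have $x_i=1$ for all $i\in B$, and $\sum_{i\notin B}w_i^2\le d^2t^2/m$. Define $\varphi$ from $\nu$ as in the proof of Lemma~\ref{lem:key}.

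Put $\gamma=\e^2/(2d)$ and $\eta=(1-\gamma)/(Q-1)$. For large $C$ we have $\eta\le\e\gamma^3/(4\log(N+1))$. Give the coordinates independent uniform labels in $[0,1]$, and let $W_s$ be the set of those with label at most $s$. For $0\le j\le Q-2$, let $V_j=W_{(j+1)\eta}\setminus W_{j\eta}$.

The strategy generates its output $y$ together with a hidden sample $x$ of $\nu$. Given $x$ on $W_{j\eta}$, let $\nu_j$ be the conditional law of $x_{V_j}$, and let $\pi_j$ be the product of its marginals. Sample $y_{V_j}$ from $\pi_j$, and then sample $x_{V_j}$ using the coupling of Lemma~\ref{lem:marton}. In the last round, sample the remaining coordinates of $y$ from $\mu$, and those of $x$ from their conditional law. Then $x$ has law $\nu$ and is independent of the labels.

As in \eqref{eq:first}, the expected relative entropy of $\pi_j$ is $\eta\varphi'(j\eta)$. Since $\varphi$ is convex and increasing, the cost is at most $\varphi(1)=D$. By the chain rule and convexity,
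\[
\sum_j\E\,\KL{\nu_j}{\pi_j}=\sum_j\big[\varphi((j+1)\eta)-\varphi(j\eta)-\eta\varphi'(j\eta)\big]\le\eta\,\varphi'(1-\gamma)\le\eta D/\gamma .
\]

Finally, $f(y)\ge t-\sum_iw_i(x)\one\{y_i\ne x_i\}$. The coordinates of the last round contribute at most $\gamma dt$ to the expectation of this sum. In the other rounds $y_i=x_i$ for $i\in B$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:marton}, the remaining coordinates contribute at most
\[
\Big(\frac{d^2t^2}m\Big)^{1/2}\Big(\frac{2\eta D}\gamma\Big)^{1/2}\le\gamma dt .
\]
The expected loss is thus at most $2\gamma dt=\e^2t$. By Markov's inequality, $f(y)\ge(1-\e)t$ with probability at least $1-\e$.
\end{proof}

\end{document}
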